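\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}} \def\Z{{\mathbb Z}} \def\bP{{\bf P}} \def\bE{{\bf E}}
\def\one{{\bf 1}} \def\ve{\varepsilon} \def\pa{\partial}
\def\ol{\overline} \def\wt{\widetilde} \def\sm{\setminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Internal DLA on planar networks]{Logarithmic fluctuations of internal DLA on isoradial and other planar networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an internal DLA cluster of $n$ particles stays within distance $O(\log n)$ of a deterministic set, the divisible sandpile, on a class of networks in the plane which need not have any symmetry. The class contains all doubly periodic networks. It also contains all isoradial and orthodiagonal graphs of bounded geometry whose vertices are equidistributed at a power rate, such as the isoradial graphs of Penrose tilings. On each of these networks the averaged fluctuations have the same Gaussian limit as on $\Z^2$.
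\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Internal diffusion limited aggregation (internal DLA) was introduced by P.~Meakin and J.~M.~Deutch \cite{MD86} and by P.~Diaconis and W.~Fulton \cite{DF91}. Particles are released one at a time from a fixed vertex, and each of them walks at random until it finds an empty vertex. G.~Lawler, M.~Bramson and D.~Griffeath \cite{LBG92} proved that on $\Z^d$ the cluster is asymptotically a ball, and G.~Lawler \cite{Law95} bounded the error by a power of the radius. The much smaller errors seen in simulations were explained by D.~Jerison, L.~Levine and S.~Sheffield \cite{JLS12} and by A.~Asselah and A.~Gaudilli\`ere \cite{AG13a,AG13b}: on $\Z^2$ the fluctuations are at most logarithmic. Their averages converge to a variant of the Gaussian free field \cite{JLS14}.

One expects this behavior to be {\em universal}, that is, independent of the lattice. The proofs on $\Z^2$, however, rely on a second order expansion of the Green's function and on an almost exact mean value property of discs. In less symmetric settings one has inner bounds and limit shapes (see, e.g., \cite{DLYY13} for percolation clusters and \cite{BG24} for mated-CRT maps), or polynomial error bounds (see D.~Darrow \cite{Dar24} for extended sources in $\Z^2$). To our knowledge, the logarithmic bound has not been proved on any aperiodic lattice.

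There is also a difficulty with the statement itself. On an irregular lattice the cluster may differ from a disc by a power of its radius for deterministic reasons (see Remark~\ref{RemNotDisc}). So the fluctuations have to be measured from a set which is not known explicitly. We use the divisible sandpile of L.~Levine and Y.~Peres \cite{LP09}, and we replace explicit formulas by a regularity theorem for its boundary.

\subsection{Preliminary definitions}

A {\em network} is a set $V\subset\R^2$ with symmetric conductances $c_{xy}\ge0$. Pairs with $c_{xy}>0$ are called edges, and they are allowed to cross. The random walk $X$ steps from $x$ to $y$ with probability proportional to $c_{xy}$. The Laplacian is
\[
[Lf](x):=\sum_y c_{xy}(f(y)-f(x)).
\]
We fix $K\ge1$ and $\alpha\in(0,1)$ and make two assumptions. The first is bounded geometry:
\begin{quotation}
{\bf (G)} Distinct vertices are at least $1/K$ apart, and each point of $\R^2$ is within $K$ of a vertex. Edges have length at most $K$ and conductance in $[1/K,K]$. Any $x,y\in V$ are joined by a path of at most $K|x-y|$ edges.
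\end{quotation}
The second is equidistribution at a power rate:
\begin{quotation}
{\bf (E)} There is $\Phi:V\to\R^2$ such that $L\Phi=0$,
\[
|\Phi(x)-\Phi(y)-(x-y)|\le K|x-y|^{1-\alpha}\quad\text{for all }x,y\in V,
\]
and the matrices $a(x):=\frac12\sum_yc_{xy}(\Phi(y)-\Phi(x))^{\otimes2}$ satisfy
\[
\big|\#(V\cap Q)-r^2\big|+\Big|\sum_{x\in V\cap Q}a(x)-r^2I\Big|\le Kr^{2-\alpha}
\]
for each translate $Q$ of $[0,r)^2$, $r\ge1$.
\end{quotation}
Unit density and identity covariance are only a normalization. For isoradial and orthodiagonal graphs, (E) reduces to the condition on the number of vertices (see Sect.~\ref{SectExamples}).

Fix a vertex $o$ and place the origin there. The {\em internal DLA clusters} are defined by $A_0=\emptyset$ and $A_n=A_{n-1}\cup\{Y_n\}$, where $Y_n$ is the first vertex outside $A_{n-1}$ visited by a new, independent walk from $o$. In the {\em divisible sandpile}, mass $t$ is placed at $o$, and each vertex holding more than $1$ passes the excess to its neighbors in proportion to the conductances. We write $\nu_t$ for the final distribution of mass and $D_t$ for the set of vertices that have emitted mass (see Sect.~\ref{SectSandpile}).

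\subsection{Main results}

For every network satisfying (G) and (E) we prove:
\begin{itemize}
\item {\em logarithmic fluctuations} (Theorem~\ref{ThmLog}): almost surely, for all large $n$,
\[
\{z\in V:\dist(z,V\sm D_n)>C\log n\}\subset A_n\subset\{z\in V:\dist(z,D_n)\le C\log n\},
\]
where $C$ depends only on $K$ and $\alpha$;
\item a {\em universal Gaussian limit} for the discrepancy $\one_{A_n}-\nu_n$, jointly at several times (Theorem~\ref{ThmCLT}).
\end{itemize}
On $\Z^2$ the set $D_n$ is a disc up to a bounded error \cite{LP09}, so the first result contains the theorem of \cite{JLS12}. We do not prove a matching lower bound, and we make no claim for networks violating (E).

\subsection{Organization of the paper}

Sect.~\ref{SectBasic} contains examples and basic facts. In Sect.~\ref{SectBoundary} we show that $\pa D_t$ is flat on all scales, with errors that are summable over the scales. The argument combines improvement of flatness for free boundaries (see \cite{Caf98,DS11}) with the large scale regularity method of M.~Avellaneda and F.-H.~Lin \cite{AL87}. The closest result known to us is due to G.~Aleksanyan and T.~Kuusi \cite{AK24}, who treat the continuous obstacle problem with periodic coefficients. From flatness we derive a gambler's ruin estimate in $D_t$ which is sharp up to constants.

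The theorems are proved in Sect.~\ref{SectFluct}. We use harmonic martingales as in \cite{JLS12,JLS14} and a subdivision into shells of random widths as in \cite{AG13b}. Since $\nu_t$ has an exact mean value property, the inner and the outer bounds each take one step, with no iteration between them. Two technical proofs are deferred to the Appendix.

\section{Harmonic functions and the divisible sandpile. Basic facts}
\label{SectBasic}

\subsection{Notation. Standard estimates}

The letters $C,c,r_0,t_0$ denote positive constants that depend only on $K$ and $\alpha$, unless stated otherwise, and may change from line to line. Let $B(x,r):=\{y\in V:|y-x|<r\}$. For $W\subset V$, let $\pa W$ be the set of vertices outside $W$ with a neighbor in $W$, let $\ol W:=W\cup\pa W$, and let $\tau_W$ be the exit time from $W$. For finite $W$, the {\bf Green's function} $G_W(\cdot,y)$ vanishes off $W$ and solves $LG_W(\cdot,y)=-\one_y$ in $W$. It is symmetric and increasing in $W$, and
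\begin{equation}\label{Dynkin}
\bE_xf(X_{\tau_W})-f(x)=\sum_{y\in W}G_W(x,y)\,Lf(y).
\end{equation}
By (G), any two vertices are joined by a path staying within $C$ of the segment between them.

Condition (G) makes the network roughly isometric to $\Z^2$. Hence it satisfies volume doubling, the Poincar\'e inequality and Gaussian heat kernel bounds \cite{Del99,Bar17}. We use the following standard consequences, valid for $r\ge r_0$ and some $\chi\in(0,1)$.
\begin{itemize}
\item[(S1)] If $h\ge0$ is harmonic in $B(x,2r)$, then $\max_{B(x,r)}h\le C\min_{B(x,r)}h$.
\item[(S2)] If $|f|\le M$ and $|Lf|\le Mr^{-2}$ in $B(x,2r)$, then $|f(y)-f(z)|\le CM(|y-z|/r)^\chi$ for $y,z\in B(x,r)$.
\item[(S3)] $G_{B(x,r)}(y,z)\le C\log\big(2+\frac r{1+|y-z|}\big)$, and $G_{B(x,r)}(x,y)\ge c$ if $|y-x|\le r/2$.
\end{itemize}
In particular, $\sum_zG_{B(x,r)}(y,z)$ and $\sum_zG_{B(x,r)}(y,z)^2$ are at most $Cr^2$ for all $r\ge1$.

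\subsection{Examples}\label{SectExamples}

{\em Orthodiagonal graphs.} Let the plane be tiled, side to side, by polygons $P(x)\ni x$, $x\in V$, of bounded diameter. Assume that whenever $P(x)$ and $P(y)$ share a side $e^*$, the vector $y-x$ points along the outer unit normal $n$ of $P(x)$ on $e^*$, and set $c_{xy}:=|e^*|/|y-x|$ (cf.~\cite{GJN20}). Delaunay graphs with their Voronoi cells are of this kind. If $m$ denotes the midpoint of $e^*$, the divergence theorem in $P(x)$ gives
\[
\sum|e^*|\,n=0,\qquad \sum|e^*|\,n\otimes(m-x)=\Area(P(x))\,I .
\]
By the first identity, $\Phi(x)=x$ is harmonic. Summing the second over $x\in Q$, the two terms of each inner edge add up to $c_{xy}(y-x)^{\otimes2}$. So, under (G), $\sum_{V\cap Q}a=r^2I+O(r)$, and (E) reduces to
\begin{equation}\label{Count}
\#(V\cap Q)=r^2+O(r^{2-\alpha}).
\end{equation}

{\em Isoradial graphs}, with the weights $\tan\theta_e$ given by the rhombus half-angles \cite{Ken02}, are a special case. They satisfy (G) if the half-angles stay away from $0$ and $\pi/2$ (see \cite[Sect.~1.2]{ChSm11}). After a dilation, (\ref{Count}) holds for some $\alpha>0$ whenever $V$ is linearly repetitive \cite{LaP03}. This applies to either color class of the vertices of a Penrose rhombus tiling. Indeed, the tiling is linearly repetitive \cite{Sol98}, and the color of a vertex is the parity of its index, which can be read from a patch of bounded size \cite{dB81}.

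{\em Periodic networks.} For a connected network invariant under a lattice of translations, with finitely many orbits of vertices and edges, take $\Phi(x)-x$ to be the periodic corrector. Then (G) and (E) hold after a linear change of coordinates and a rescaling of the conductances. Neither operation changes $A_n$ or $D_t$ as sets of vertices.

\subsection{Lifts of smooth functions}

Condition (E) enters the estimates through the next lemma, which is proved in Appendix~\ref{SectALift}.

\begin{lemma}[\bf lifting property]\label{LemmaLift}
There are $K_1$ and $\alpha_0\in(0,1)$ with the following property. Let $r\ge1$ and let $\phi\in C^3$ satisfy $r^k|D^k\phi|\le M$, $k=1,2,3$, in the disc of radius $K_1r$ about $x\in V$. Then there is a function $\wt\phi$ on $\ol{B(x,r)}$, called a {\bf lift} of $\phi$, such that
\[
L\wt\phi=\Delta\phi\ \text{ in }B(x,r)\qquad\text{and}\qquad|\wt\phi-\phi|\le CMr^{-\alpha_0}.
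\]
\end{lemma}

\begin{corollary}\label{CorSparse}
Let $r\ge1$ and $W\subset B(x,r)$. Then
\[
\bP_x\big(X_{\tau_W}\notin B(x,r)\big)\le C\big(r^{-1}\sqrt{\#W}+r^{-\alpha_0}\big).
\]
\end{corollary}

\begin{proof}
Apply (\ref{Dynkin}) to a lift of $\frac14|\cdot-x|^2$. The left-hand side is at least $\frac14r^2$ times the probability in question, minus $Cr^{2-\alpha_0}$. The right-hand side is at most $Cr\sqrt{\#W}$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The divisible sandpile. Growth of the odometer}\label{SectSandpile}

Let $t>1$, and let $W$ be a finite set containing all vertices within $t+1$ edges of $o$. Consider the functions $u\ge0$ that vanish off $W$ and satisfy $Lu\le1-t\one_o$ in $W$. One of them is $tG_W(\cdot,o)$, and their infimum $u_t$ is again one of them. It is called the {\bf odometer}, and (cf.~\cite{LP09})
\[
D_t=\{u_t>0\},\qquad\nu_t=t\one_o+Lu_t .
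\]
By minimality, $\nu_t=1$ on $D_t$. Clearly, $\nu_t\ge0$ off $D_t$ and $\sum\nu_t=t$, so $\#D_t\le t$. By the maximum principle, $D_t$ is connected and contains $o$. Hence $\ol D_t\subset W$, so $0\le\nu_t\le\one_{\ol D_t}$ and $u_t$ does not depend on $W$.

Summation by parts gives the {\bf mean value property}:
\begin{equation}\label{MeanValue}
\sum_y\nu_t(y)h(y)=t\,h(o)\quad\text{if $h$ is harmonic in $D_t$.}
\end{equation}
If $t\le T$, then $u_t\le u_T$. The function $L(u_T-u_t)+(T-t)\one_o$ is zero on $D_t$ and nonnegative on $D_T$, so
\begin{equation}\label{TimeComp}
(T-t)\,G_{D_t}(\cdot,o)\le u_T-u_t\le(T-t)\,G_{D_T}(\cdot,o).
\end{equation}

\begin{remark}\label{RemNotDisc}
Take the rectangular grid with integer ordinates and abscissae $x_k$, where $x_0=0$, $x_1=1$ and $x_{k+1}-x_k=1+\frac12\operatorname{sign}(k)|k|^{-\alpha}$ for $k\ne0$. With Voronoi conductances it satisfies (G) and (E). The sum of abscissae over $B(o,r)$ is of order $-r^{3-\alpha}$, while the center of mass of $\nu_t$ is $o$ by (\ref{MeanValue}). So $\pa D_t$ deviates by at least $c\,t^{(1-\alpha)/2}$ from each circle about the source.
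\end{remark}

\begin{lemma}[\bf quadratic growth]\label{LemmaGrowth}
Let $r\ge r_0$ and $o\notin B(x,4r)$.

(i) If $x\notin D_t$, then $u_t\le Cr^2$ in $B(x,2r)$.

(ii) If $x\in\ol D_t$, then $\max_{B(x,r)}u_t\ge cr^2$.
\end{lemma}

\begin{proof}
(i) The function $u_t+\sum_yG_{B(x,4r)}(\cdot,y)\nu_t(y)$ is nonnegative, harmonic in $B(x,4r)$, and at most $Cr^2$ at $x$. Apply (S1).

(ii) Suppose that $u_t\le\kappa s^2$ in $B(x,s)$, where $\kappa\le1/64$ and $s\le r$ is large. For $y\in B(x,s/2)$, let $q$ be a lift of $\frac14|\cdot-y|^2$ in $B:=B(y,s/4)$, with error at most $e=Cs^{2-\alpha_0}$. The function $u_t-64\kappa(q+e)$ is subharmonic in $B\cap D_t$, and it is nonpositive on $\pa B$ and on $B\sm D_t$. Thus $u_t(y)\le128\kappa e\le\kappa(s/2)^2$ whenever $s\ge s_0$, where $s_0>4K$ does not depend on $\kappa$.

Starting from $s=r$ and iterating, we get $u_t\le\kappa s_0^2$ in $B(x,s_0/2)$. This ball contains a vertex at which $Lu_t=1$, together with its neighbors. Hence $\kappa\ge c$.
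\end{proof}

\subsection{The abelian property}\label{SectAbel}

Give each vertex an infinite stack of independent steps of the walk, and put $n$ particles at $o$. To {\em stabilize} $W\subset V$ means to repeat the following while possible: choose a vertex of $W$ holding at least two particles, and move one of them by the next step in its stack. The outcome does not depend on the order of the moves \cite{DF91}. Let $A^W$ be the set of occupied vertices of $W$ at the end.

Then $A^V$ has the law of $A_n$. For $W\subset W'$, one can stabilize $W'$ by stabilizing $W$ first, so $A^W\subset A^{W'}$. If no particle ends outside $W$, then $A^W=A^V$.

Let $W\ni o$ be finite. Move the particles one at a time, each until it settles or leaves $W$, and call their final positions $Z_1,\dots,Z_n$. If $h$ is harmonic in $W$, the conditional mean of $h(Z_i)$ given the previous walks is $h(o)$. Therefore
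\begin{equation}\label{Product}
\bE\prod_{i=1}^n\big(1+\lambda h(Z_i)\big)=(1+\lambda h(o))^n\quad\text{for all }\lambda\in\R.
\end{equation}

\section{The boundary of the divisible sandpile}\label{SectBoundary}

In this section $R:=\sqrt t$ and $t\ge t_0$.

\subsection{Comparison with the obstacle problem. The limit shape}

A continuous function $v\ge0$ on an open subset of $\R^2$ is called a {\bf solution} if $0\le\Delta v\le1$ in the sense of distributions and $\Delta v=1$ on $\{v>0\}$. We use the following classical facts (see \cite{Caf98}).
\begin{itemize}
\item In a disc there is a solution with any given continuous nonnegative boundary values.
\item Locally uniform limits of solutions are solutions.
\item If $v,v'$ are solutions, then $|v-v'|$ is subharmonic.
\item If $v(z)>0$, then $\max v\ge s^2/4$ over each closed disc of radius $s$ about $z$ lying in the domain.
\end{itemize}

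\begin{lemma}\label{LemmaApprox}
There is $\beta\in(0,1)$ with the following property. If $r\ge r_0$, $o\notin B(x,4r)$ and $u_t\le Mr^2$ in $B(x,4r)$, then some solution $v$ in the disc of radius $r$ about $x$ satisfies $|u_t-v|\le C(M)r^{2-\beta}$ in $B(x,r)$.
\end{lemma}

\begin{proof}
Here constants may depend on $M$. Call $f$ {\em regular} if $0\le f\le Cr^2$ and $|f(y)-f(z)|\le Cr^2(|y-z|/r)^\chi$. By (S2), the restriction of $u_t$ to $B(x,2r)$ extends to a regular function $g$ on $\R^2$. Let $v$ be the solution in the disc with boundary values $g$, extended by $g$ outside. In the disc, $v$ is the harmonic extension of $g$ minus the Green potential of a bounded function. So $v$ is regular too.

Let $\eta:=r^{-\alpha_0/4}$, $B:=B(x,(1-\eta)r)$, and let $\phi$ be a mollification of $v$ at scale $\eta r$. Let $w$ be a lift of $\phi$ in $B$. With $e:=Cr^2(\eta^\chi+r^{-\alpha_0}\eta^{-3})$ and $C$ large, we have
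\[
|w-v|\le e\ \text{ on }\ol B,\qquad |u_t-v|\le e\ \text{ on }B(x,2r)\sm B .
\]
Also, $Lw\le1$ in $B$, with equality wherever $v>e$.

The function $u_t-w-2e$ is nonpositive on $\pa B$ and on $B\sm D_t$, and subharmonic in $B\cap D_t$. So it is nonpositive in $B$. The function $w-u_t-2e$ is nonpositive on $\pa B$. Where it is positive, $v>e$ and thus $Lw=1\ge Lu_t$. So it is nonpositive in $B$ as well, and $|u_t-v|\le3e$ in $B(x,r)$.
\end{proof}

\begin{proposition}[\bf limit shape]\label{PropShape}
Let $\varrho:=\pi^{-1/2}$. We have $u_t\ge cR^2$ in $B(o,cR)$. For each $\ve>0$ and all $t\ge t_0(\ve)$,
\[
B(o,(\varrho-\ve)R)\subset D_t\subset B(o,(\varrho+\ve)R)
\]
and $|u_t(y)-R^2U(y/R)|\le\ve R^2$ for $|y|\ge\ve R$. Here
\[
U(z):=\tfrac14(|z|^2-\varrho^2)-\tfrac12\varrho^2\log(|z|/\varrho)\quad\text{for }|z|\le\varrho,
\]
and $U(z):=0$ otherwise.
\end{proposition}

\begin{proof}
Let $B=B(o,\kappa R)$. By the maximum principle, $u_t\ge tG_B(\cdot,o)-\sum_yG_B(\cdot,y)$. For small $\kappa$, (S3) gives the first claim. Next, let $x\in\pa D_t$. By Lemma~\ref{LemmaGrowth} and (S2), $D_t$ contains a ball of radius $c|x|$, so $|x|^2\le Ct$. Hence $D_t\subset B(o,CR)$, and
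\[
u_t(y)\le tG_{D_t}(y,o)\le Ct\log\big(2+R/(1+|y|)\big).
\]

Take any sequence $t\to\infty$; the network may vary along it. By (S2) and the Arzel\`a--Ascoli theorem, along a subsequence the functions $R^{-2}u_t(R\,\cdot)$ converge locally uniformly in $\R^2\sm\{0\}$ to some $U_*$ with bounded support. By Lemma~\ref{LemmaApprox}, $U_*$ is a solution there. Near $0$ it is positive and grows at most logarithmically, so it is a multiple of $\log|z|$ plus a smooth function.

If $U_*'$ is a rotation of $U_*$, then $|U_*-U_*'|$ is subharmonic in all of $\R^2$ and has bounded support, so it vanishes. Thus $U_*$ is radial. By the maximum principle, $\{U_*>0\}$ is a punctured disc of some radius $\varrho_*$. Since $U_*$ is $C^1$ away from $0$, it is given by the formula for $U$ with $\varrho_*$ in place of $\varrho$. The convergence and Lemma~\ref{LemmaGrowth}(ii) give the inclusions with $\varrho_*$. Finally, $\#D_t\le t\le\#\ol D_t$ and (E) imply $\pi\varrho_*^2=1$.
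\end{proof}

\subsection{Flatness on all scales}

A {\bf half-plane solution} is a function $p=\frac12(\ell_p)_+^2$, where $\ell_p$ is affine and $|\nabla\ell_p|=1$. The next lemma belongs to the classical theory. A proof is included in Appendix~\ref{SectAFlat}.

\begin{lemma}[\bf improvement of flatness]\label{LemmaImprove}
There are $\theta,\ve_0\in(0,\frac14)$ with the following property. Let $v$ be a solution in the unit disc, and let $p$ be a half-plane solution with $|\ell_p(0)|\le\ve_0$ and $|v-p|\le\ve\le\ve_0$. Then some half-plane solution $p'$ satisfies $|v-p'|\le\frac18\ve\theta^2$ for $|z|\le\theta$.
\end{lemma}

\begin{proposition}\label{PropFlat}
There are $C_0,\delta_0>0$ and $\gamma\in(0,\alpha_0]$ such that the following holds with
\[
\eta(r):=C_0\big(r^{-\gamma}+(r/R)^\gamma\big).
\]
For each $x\in\pa D_t$ there is a function $\ell(y)=(y-x)\cdot n_x$, $|n_x|=1$, such that for all $1\le r\le\delta_0R$ and $y\in B(x,r)$,
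\begin{equation}\label{FlatSet}
\ell(y)>\eta(r)r\ \Rightarrow\ y\in D_t,\qquad \ell(y)<-\eta(r)r\ \Rightarrow\ y\notin D_t,
\end{equation}
\begin{equation}\label{FlatFun}
|u_t(y)-\tfrac12\ell(y)_+^2|\le\eta(r)r^2 .
\end{equation}
\end{proposition}

\begin{proof}
All radii below are so small compared to $R$ that $o\notin B(x,8r)$. Say that scale $r$ is {\em $\ve$-flat} if $|u_t-p|\le\ve r^2$ in $B(x,r)$ for some half-plane solution $p$. Suppose this holds with $\ve$ small and $r$ large, and put $s:=C(\sqrt\ve\,r+1)$. For $y\in B(x,r/2)$ we have
\begin{equation}\label{FlatOne}
\ell_p(y)>s\ \Rightarrow\ y\in D_t,\qquad\ell_p(y)<-s\ \Rightarrow\ y\notin\ol D_t .
\end{equation}
The first implication is immediate. The second is Lemma~\ref{LemmaGrowth}(ii) in $B(y,s)$, where $p=0$. In particular, $|\ell_p(x)|\le s$.

By Lemmas~\ref{LemmaGrowth}(i) and~\ref{LemmaApprox}, there is a solution $v$ with $|u_t-v|\le Cr^{2-\beta}$ in $B(x,r)$. Both $v$ and $p$ are $Cr$-Lipschitz within distance $3r/4$ of $x$. So $|v-p|\le(\ve+Cr^{-\beta})r^2$ in the whole disc of radius $r/2$. Applying Lemma~\ref{LemmaImprove} in this disc, we find constants $\ve_*,r_*$ such that, for $\ve\le\ve_*$ and $r\ge r_*$,
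\begin{equation}\label{Step}
\text{$r$ is $\ve$-flat}\quad\Rightarrow\quad\text{$\theta r/2$ is $(\tfrac12\ve+Cr^{-\beta})$-flat.}
\end{equation}
Increase $r_*$ so that $Cr_*^{-\beta}\le\ve_*/2$.

Within distance $\delta$ of a point of the circle $|z|=\varrho$, the function $U$ differs from a half-plane solution by $O(\delta^3)$. By Proposition~\ref{PropShape}, we can fix $\delta$ so that the scale $\delta R$ is $\ve_*$-flat for all large $t$ and all $x\in\pa D_t$. Now iterate (\ref{Step}). Each scale $\rho_j:=(\theta/2)^j\delta R\ge r_*$ is $\ve_j$-flat, with
\[
\ve_j\le\min\{\ve_*,\ 2^{-j}\ve_*+C\rho_j^{-\beta}\}.
\]
For small $\gamma$ this gives $\sqrt{\ve_j}+1/\rho_j\le C\omega_j$, where $\omega_j:=\rho_j^{-\gamma}+(\rho_j/R)^\gamma$.

Let $p_j$ be the half-plane solution at scale $\rho_j$, and $n_j:=\nabla\ell_{p_j}$. Then $|n_{j+1}-n_j|\le C\omega_j$. Otherwise, by (\ref{FlatOne}) at the two scales, the vertices in some closed disc of radius $K$ would lie both in $D_t$ and outside it. Choose $j_0$ with $\rho_{j_0}$ comparable to $\sqrt R$, and put $n_x:=n_{j_0}$. The numbers $\omega_j$ grow geometrically, up to a constant factor, as $j$ moves away from $j_0$ in either direction. Hence $|n_j-n_x|\le C\omega_j$, and $|\ell_{p_j}-\ell|\le C\omega_j\rho_j$ in $B(x,\rho_j)$.

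For $r_*\le r\le\delta R/2$, both claims follow by using the least $\rho_j\ge2r$. For $r<r_*$ they hold once $C_0$ is large.
\end{proof}

For $y\in D_t$, let $d_t(y):=\dist(y,\pa D_t)$ be the {\bf depth} of $y$. Note that $d_t(y)\ge1/K$.

\begin{corollary}\label{CorDepth}
There are $d_0,\delta_1>0$ with the following properties. If $d:=d_t(y)\in[d_0,\delta_1R]$ and $x\in\pa D_t$ is closest to $y$, then $\ell(y)\ge d/2$. For all $y\in D_t$ with $d_t(y)\ge d_0$,
\begin{equation}\label{ULower}
u_t(y)\ge c\,d_t(y)^2 .
\end{equation}
\end{corollary}

\begin{proof}
Choose $d_0,\delta_1$ so that $\eta(2d)<1/100$ in this range and $d_0$ is large. If $\ell(y)<d/2$, then a vertex within $K$ of $y-\frac34d\,n_x$ lies outside $D_t$, by (\ref{FlatSet}). A path from $y$ to this vertex then meets $\pa D_t$ within $\frac34d+C<d$ of $y$, which is impossible. Now (\ref{ULower}) follows from (\ref{FlatFun}) for $d\le\delta_1R$, and from Proposition~\ref{PropShape} for $d>\delta_1R$.
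\end{proof}

\subsection{Gambler's ruin. The Green's function of $D_t$}

\begin{proposition}\label{PropRuin}
Let $D=D_t$. After increasing $d_0$, for all $y\in D$ and $r>0$,
\begin{equation}\label{Ruin}
\bP_y(\tau_{B(y,r)}<\tau_D)\le C\,d_t(y)/r,
\end{equation}
\begin{equation}\label{Hopf}
G_D(y,o)\ge c\,d_t(y)/R\quad\text{if }d_t(y)\ge d_0 .
\end{equation}
\end{proposition}

\begin{remark}
On a single scale we use linear and quadratic harmonic polynomials as barriers, as is done for straight boundaries in \cite[Sect.~3.4]{ChSm11}. The losses accumulate to a bounded factor because $\eta$ is summable over geometric scales.
\end{remark}

\begin{proof}
By Proposition~\ref{PropShape}, (S3) and a chain of Harnack inequalities,
\begin{equation}\label{Deep}
G_D(z,o)\ge c(\kappa)\quad\text{if }d_t(z)\ge\kappa R\text{ and }t\ge t_0(\kappa).
\end{equation}
So we may assume that $d:=d_t(y)\le\delta R/16$, where $\delta\le\min\{\delta_0,\delta_1\}$ is a small constant.

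Let $x\in\pa D$ be closest to $y$. Put $\rho_0:=2\max\{d,d_0\}$ and $\rho_k:=4^k\rho_0$, and let $J$ be the last index with $2\rho_J\le\delta R$. Let $\sigma_0:=0$, and $\sigma_k:=\tau_{B(x,\rho_k)}$ for $k\ge1$. Define
\[
M_k:=\bE_y[\ell(X_{\sigma_k});\,\sigma_k<\tau_D],\qquad Q_k:=\rho_k\,\bP_y(\sigma_k<\tau_D),\qquad\eta_k:=\eta(2\rho_{k+1}).
\]
The sum $\sum_{k<J}\eta_k\le C(d_0^{-\gamma}+\delta^\gamma)$ can be made as small as we wish.

Fix $k<J$ and write $r=\rho_{k+1}$. On the event $\sigma_k<\tau_D$, run the walk from $z=X_{\sigma_k}$ until $\sigma_{k+1}\wedge\tau_D$. If it stops outside $D$, it stops at a neighbor of $D$, where $|\ell|\le C\eta_kr$ by (\ref{FlatSet}). Optional stopping for a lift of $\ell$ in $B(x,r)$ gives
\begin{equation}\label{MStep}
|M_{k+1}-M_k|\le C\eta_kQ_k .
\end{equation}
Next consider the harmonic polynomial
\[
\psi(w):=\big((w-z)\cdot n_x^\perp\big)^2-\ell(w)^2+10r\,\ell(w).
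\]
At each possible stopping point we have $-C\eta_kr\le\ell\le2r$, so $-\ell^2+10r\ell\ge8r\ell_+-C\eta_kr^2$. Suppose the stopping point $w$ lies in $D$, so that $|w-x|\ge r$. Since $|z-x|\le r/4+K$, either $|(w-z)\cdot n_x^\perp|\ge r/4$ or $\ell(w)\ge r/2$. In both cases $\psi(w)\ge r^2/16-C\eta_kr^2$. Also, $\psi(z)\le10r\ell(z)$. Optional stopping for a lift of $\psi$ therefore gives
\begin{equation}\label{QStep}
Q_{k+1}\le160M_k+C\eta_kQ_k .
\end{equation}
We have $|M_0|\le Q_0=\rho_0$. If $\sum\eta_k$ is small enough, (\ref{MStep}) and (\ref{QStep}) imply by induction that
\[
Q_k\le200\rho_0\quad\text{and}\quad|M_k-M_0|\le\rho_0/8\qquad\text{for all }k\le J .
\]
The first bound gives (\ref{Ruin}), because $\rho_0\le Cd$, $\rho_J\ge cR$ and $D\subset B(o,R)$.

If $d\ge d_0$, then $M_0\ge\rho_0/4$ by Corollary~\ref{CorDepth}, so $M_J\ge\rho_0/8$. Together with the bound on $Q_J$, this yields
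\[
\bP_y\big(\sigma_J<\tau_D,\ \ell(X_{\sigma_J})\ge\rho_J/3200\big)\ge c\,d/R .
\]
On this event $d_t(X_{\sigma_J})\ge cR$, by (\ref{FlatSet}) and the smallness of $\delta$. As $G_D(\cdot,o)$ is superharmonic in $D$, (\ref{Hopf}) follows from (\ref{Deep}).
\end{proof}

\begin{corollary}\label{CorGreen}
For all $y,z\in D_t$,
\[
G_{D_t}(y,z)\le\frac{C\,d_t(z)}{1+|y-z|},\qquad\text{and hence}\qquad\sum_yG_{D_t}(y,z)^2\le C\,d_t(z)^2\log t .
\]
\end{corollary}

\begin{proof}
Write $G=G_{D_t}$ and $m(y,s):=\max_{|w-y|\ge s}G(w,y)$. We claim that
\begin{equation}\label{mBound}
m(y,s)\le C\quad\text{if }s\ge\max\{K,\ d_t(y)/8\}.
\end{equation}
By the maximum principle, the maximum is attained at some $w$ with $|w-y|<s+K$. We may assume $w\in D_t$, and then $d_t(w)\le Cs$. Stop the walk from $w$ when it leaves $B(w,\Lambda s)$. For a large constant $\Lambda$, (S3) and (\ref{Ruin}) give $m(y,s)\le C+\frac12m(y,s)$, which proves (\ref{mBound}).

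Let $s:=\max\{d_t(z),4K,r_0\}$ and $r:=|y-z|$. If $r<s$, then $G(y,z)\le G_{B(z,s)}(y,z)+m(z,s)\le Cs/(1+r)$. If $r\ge s$, then $d_t(y)\le2r$, and
\[
G(z,y)\le\bP_z(\tau_{B(z,r/2)}<\tau_{D_t})\cdot m(y,r/4)\le C\,d_t(z)/r .\qedhere
\]
\end{proof}

\begin{lemma}[\bf speed of the boundary]\label{LemmaSpeed}
There is $C_1$ such that the following holds for $t\le T\le2t$.

(i) If $y\in D_T\sm D_t$, then $d_T(y)+\dist(y,D_t)\le C(1+(T-t)/R)$.

(ii) If $C\le m\le cR$ and $T-t\ge C_1mR$, then $\dist(\ol D_t,V\sm D_T)\ge m$.
\end{lemma}

\begin{proof}
(i) Put $\mu:=1+(T-t)/R$. Since $|y|\ge cR$, (\ref{TimeComp}) and Corollary~\ref{CorGreen} give $u_T(y)\le C\mu\,d_T(y)$. By (\ref{ULower}), $d_T(y)\le C\mu$. Hence $u_T\le C\mu^2$ everywhere outside $D_t$, and Lemma~\ref{LemmaGrowth}(ii) bounds $\dist(y,D_t)$.

(ii) Suppose that $w\notin D_T$ and $\dist(w,\ol D_t)<m$. Then some $x\in\pa D_t$ lies within $m+C$ of $w$. Let $y$ be a vertex within $K$ of $x+mn_x$. By (\ref{FlatSet}), $y\in D_t$ and $d_t(y)\ge m/2$. So (\ref{TimeComp}) and (\ref{Hopf}) give $u_T(y)\ge cC_1m^2$. On the other hand, Lemma~\ref{LemmaGrowth}(i) at $w$ gives $u_T(y)\le Cm^2$. This is a contradiction if $C_1$ is large.
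\end{proof}

\section{Fluctuation theorems}\label{SectFluct}

\subsection{Thin tentacles}

The following is a version of estimates from \cite{JLS12} and \cite{AG13b}. We use the construction of Sect.~\ref{SectAbel}.

\begin{lemma}\label{LemmaTentacle}
Let $D\ni o$ be finite, $x\in\pa D$ and $o\notin B(x,m)$. Stabilize $D\sm B(x,m)$, and let $N_0$ be the resulting number of particles in $B(x,m)$. Given this history, the probability that the stabilization of $D$ brings a particle to $x$ is at most $\exp(2\sqrt{N_0}-m/b)$, where $b=b(K,\alpha)$.
\end{lemma}

\begin{proof}
Put $\rho_0:=m$. Given $\rho_j$ and $N_j$, let $w:=b\sqrt{N_j}$ and $\rho_{j+1}:=\rho_j-w$. If $N_j=0$ or $\rho_{j+1}\le0$, stop and set all later $N_i$ to zero. Otherwise stabilize $D\sm B(x,\rho_{j+1})$, and let $N_{j+1}$ be the number of particles in $B(x,\rho_{j+1})$. If the stabilization of $D$ brings a particle to $x$, the procedure must stop for the second reason, and so $b\sum_j\sqrt{N_j}\ge m$.

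During stage $j$ only the $N_j$ particles in $B(x,\rho_j)$ can move. We release them one at a time. They start at distance at least $\rho_j-K$ from $x$, and at most $N_j$ vertices of $B(x,\rho_j)$ are ever occupied. Take $b>4K$. A particle reaching $B(x,\rho_{j+1})$ first enters $B(x,\rho_j-w/2)$ at some vertex $y$, and then leaves $B(y,w/4)$ through occupied vertices. By Corollary~\ref{CorSparse}, for large $b$ this has conditional probability at most $1/13$. So, given the past, $N':=N_{j+1}$ is dominated by a binomial variable with parameters $N:=N_j$ and $1/13$.

For $N\ge1$ we have $2\sqrt{N'}\le\frac12\sqrt N+2N'/\sqrt N$. Using $e^{2s}-1\le(e^2-1)s$ on $[0,1]$, we get
\[
\bE\big[e^{2\sqrt{N'}}\,\big|\,\text{past}\big]\le\exp\Big(\frac{\sqrt N}2+\frac{e^2-1}{13}\sqrt N\Big)\le e^{\sqrt N}.
\]
Thus $\exp\big(\sum_{i<j}\sqrt{N_i}+2\sqrt{N_j}\big)$ is a supermartingale, and the claim follows from Markov's inequality.
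\end{proof}

\subsection{Logarithmic fluctuations}

\begin{theorem}\label{ThmLog}
Assume {\rm(G)} and {\rm(E)}. For each $p>0$ there is $C=C(p,K,\alpha)$ such that for all $n\ge n_0(p,K,\alpha)$, with probability at least $1-n^{-p}$,
\begin{equation}\label{Sandwich}
\ol D_{n-C\sqrt n\log n}\subset A_n\subset D_{n+C\sqrt n\log n}
\end{equation}
and
\begin{equation}\label{Main}
\{z\in V:\dist(z,V\sm D_n)>C\log n\}\subset A_n\subset\{z\in V:\dist(z,D_n)\le C\log n\}.
\end{equation}
In particular (take $p=2$), almost surely both hold for all large $n$.
\end{theorem}

\begin{proof}
Let $R:=\sqrt n$.

\smallskip
{\em The inner bound.} Fix $z\in D_n\sm\{o\}$ with $d:=d_n(z)\ge d_0$, and put $g:=G_{D_n}(\cdot,z)$. Since $-Lu_n=n\one_o-1$ in $D_n$,
\begin{equation}\label{uAsG}
u_n(z)=n\,g(o)-\sum_yg(y).
\end{equation}
Stabilize $W:=D_n\sm\{z\}$. If $z\notin A^{D_n}$, then no particle ends at $z$. In this case the $Z_i$ lying in $D_n$ are distinct, and $g$ vanishes at the others. Let $\lambda>0$ satisfy $\lambda g\le\frac12$. On this event,
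\[
\prod_i(1-\lambda g(Z_i))\ge\prod_{y\in D_n}(1-\lambda g(y))\ge\exp\Big(-\lambda\sum g-\lambda^2\sum g^2\Big).
\]
By (\ref{Product}), the left-hand side has mean at most $e^{-\lambda ng(o)}$. Markov's inequality, (\ref{uAsG}), (\ref{ULower}) and Corollary~\ref{CorGreen} give
\[
\bP(z\notin A^{D_n})\le\exp\Big(-\lambda u_n(z)+\lambda^2\sum g^2\Big)\le\exp\big(-c\lambda d^2+C\lambda^2d^2\log n\big).
\]
By (S3), $g\le C\log n$. So we may take $\lambda$ to be a small multiple of $1/\log n$, which gives the bound $\exp(-cd^2/\log n)$.

Put $l:=\Lambda\log n$, with $\Lambda=\Lambda(p,K,\alpha)$ large. By a union bound, the event
\[
\mathcal I:=\big\{z\in A^{D_n}\text{ for all }z\in D_n\text{ with }d_n(z)\ge l\big\}
\]
has probability at least $1-\frac12n^{-p}$. Let $s:=n-C_1lR$. By Lemma~\ref{LemmaSpeed}(ii), $\ol D_s\subset A^{D_n}$ on $\mathcal I$. This proves the left inclusions in (\ref{Sandwich}) and (\ref{Main}).

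\smallskip
{\em The outer bound.} Let $m:=\Lambda'\log n$, where $\Lambda'\ge1$ is chosen later. From now on, constants may depend on $p$ and $\Lambda$, but not on $\Lambda'$. Put
\[
T:=n+2C_1mR,\qquad T':=T+2C_1m\sqrt T .
\]
Fix $x\in\pa D_T$. By Lemma~\ref{LemmaSpeed},
\[
W:=D_T\sm B(x,m)\supset D_n,\qquad B(x,2m)\subset D_{T'},\qquad d_{T'}(x)\le Cm .
\]
The function $h:=G_{D_{T'}}(\cdot,x)$ is nonnegative and harmonic in $W$. By (S3) and Corollary~\ref{CorGreen},
\begin{equation}\label{hBounds}
h\ge c\ \text{ in }B(x,m),\qquad h(o)\le Cm/R,\qquad\sum h^2\le Cm^2\log n .
\end{equation}
Stabilize $W$, and let $N_0$ be the number of particles ending in $B(x,m)$. On $\mathcal I$, each vertex of $\ol D_s$ is one of the $Z_i$. By (\ref{MeanValue}), $\sum_{\ol D_s}h\ge\sum\nu_sh=s\,h(o)$. Using $\log(1+\xi)\ge\xi-\xi^2$ for $\xi\ge0$ and (\ref{hBounds}), we obtain, on $\mathcal I$,
\[
\prod_i\Big(1+\frac{h(Z_i)}m\Big)\ge\exp\Big(\frac{cN_0}m+\frac{s\,h(o)}m-C\log n\Big).
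\]
By (\ref{Product}), the left-hand side has mean at most $e^{nh(o)/m}$. Since $(n-s)h(o)/m\le C\log n$, Markov's inequality gives
\[
\bP(\mathcal I,\ N_0\ge N)\le\exp(C\log n-cN/m).
\]
For $N=C_2m\log n$, with $C_2$ large but independent of $\Lambda'$, this is at most $n^{-p-2}$.

If $N_0<N$, then by Lemma~\ref{LemmaTentacle} the stabilization of $D_T$ brings a particle to $x$ with conditional probability at most
\[
\exp\big((2\sqrt{C_2\Lambda'}-\Lambda'/b)\log n\big).
\]
Choose $\Lambda'$ so that this is at most $n^{-p-2}$. There are at most $Cn$ vertices $x\in\pa D_T$. Hence, with probability at least $1-n^{-p}$, the event $\mathcal I$ holds and no particle leaves $D_T$. Then $A^V=A^{D_T}\subset D_T$. This is the right inclusion in (\ref{Sandwich}), and the one in (\ref{Main}) follows by Lemma~\ref{LemmaSpeed}(i).
\end{proof}

\subsection{The Gaussian limit}

For $\tau>0$, let $\Omega_\tau$ be the disc of area $\tau$ about the origin. For a Lipschitz function $f$ on $\R^2$, put
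\[
\mathcal X_n(\tau,f):=\frac1{\sqrt n}\sum_{y\in V}\big(\one_{A_{\lfloor\tau n\rfloor}}(y)-\nu_{\lfloor\tau n\rfloor}(y)\big)\,f(y/\sqrt n).
\]

\begin{theorem}\label{ThmCLT}
Assume {\rm(G)} and {\rm(E)}. For any finite family of pairs $(\tau_j,f_j)$, the variables $\mathcal X_n(\tau_j,f_j)$ converge jointly in law to a centered Gaussian vector with covariances
\[
\int_{\Omega_{\tau_j}\cap\,\Omega_{\tau_k}}\big(h_j(z)-h_j(0)\big)\big(h_k(z)-h_k(0)\big)\,dz,
\]
where $h_j$ is the harmonic function in $\Omega_{\tau_j}$ with boundary values $f_j$.
\end{theorem}

\begin{remark}
The limit does not depend on the network. On $\Z^d$, limits of this type were found in \cite{JLS14}, and we follow the martingale argument of that paper.
\end{remark}

\begin{proof}
Consider one pair $(\tau,f)$, with harmonic extension $h$; constants may now depend on this pair. Let $N:=\lfloor\tau n\rfloor$, and let $s<N<T$ be the times in (\ref{Sandwich}) for $A_N$ and $p=2$, with the constant so large that $\ol D_s\subset D_N$ and $\ol D_N\subset D_T$. Write $F:=f(\cdot/\sqrt n)$, and let $H$ be harmonic in $D_T$ and equal to $F$ outside. By (\ref{Ruin}), for $y\in D_T$,
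\[
|H(y)-F(y)|\le C\inf_{r\ge1}\Big(\frac r{\sqrt n}+\frac{d_T(y)}r\Big)\le C\Big(\frac{d_T(y)}{\sqrt n}\Big)^{1/2}.
\]

On the event (\ref{Sandwich}), both $\one_{A_N}$ and $\nu_N$ dominate $\nu_s$ and have mass $N$. So their difference has $\ell^1$-norm at most $2(N-s)\le C\sqrt n\log n$. It is supported in $D_T\sm D_s$, where $d_T\le C\log n$ by Lemma~\ref{LemmaSpeed}(i). Thus replacing $F$ by $H$ changes $\mathcal X_n(\tau,f)$ by $O(n^{-1/4}\log^{3/2}n)$.

Let $Y_i'$ be the position of the $i$-th walk when it first leaves $A_{i-1}\cap D_T$. The variables $\xi_i:=H(Y_i')-H(o)$ are uniformly bounded martingale differences for the filtration generated by the walks. On the event (\ref{Sandwich}), $Y_i'=Y_i$ for all $i\le N$. Since $\sum\nu_NH=NH(o)$,
\[
\mathcal X_n(\tau,f)-\frac1{\sqrt n}\sum_{i\le N}\xi_i\to0\quad\text{in probability.}
\]

Given $\ve>0$, choose a harmonic polynomial $P$ with $|P-h|\le\ve$ in $\ol\Omega_\tau$. Compare $H$ with a lift of $P(\cdot/\sqrt n)$. By Proposition~\ref{PropShape} and the maximum principle, $|H-P(\cdot/\sqrt n)|\le\ve+o(1)$ on $\ol D_T$.

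Now take two pairs, with the corresponding $N_j,H_j,\xi^j_i$ and $N_k,H_k,\xi^k_i$. With probability tending to one,
\[
\frac1n\sum_{i\le N_j\wedge N_k}\xi_i^j\xi_i^k=\frac1n\sum_{y\in A_{N_j\wedge N_k}}\big(H_j(y)-H_j(o)\big)\big(H_k(y)-H_k(o)\big).
\]
By (\ref{Sandwich}), Proposition~\ref{PropShape} and (E), the right-hand side converges in probability to the stated integral. The central limit theorem for martingale arrays with uniformly small increments \cite[Theorem~3.2]{HH80}, applied to linear combinations, completes the proof.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{LemmaLift}}\label{SectALift}

Let $B=B(x,r)$, and normalize $\Phi(x)=x$. Then $|\Phi(y)-y|\le Cr^{1-\alpha}$ on $\ol B$, and $\Phi$ has bounded increments along edges. Choose $K_1$ so that $\ol B$ and $\Phi(\ol B)$ lie in the disc of radius $K_1r$. Since $L\Phi=0$, Taylor's formula gives
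\[
f(y):=L(\phi\circ\Phi)(y)-\Delta\phi(y)=\operatorname{tr}\big[(a(y)-I)D^2\phi(y)\big]+O(Mr^{-2-\alpha}),\quad y\in B .
\]
Put $\wt\phi:=\phi\circ\Phi+\sum_yG_B(\cdot,y)f(y)$. Then $L\wt\phi=\Delta\phi$ in $B$. The difference $\phi\circ\Phi-\phi$ and the error term in $f$ contribute $O(Mr^{-\alpha})$ to $\wt\phi-\phi$. It remains to bound, for $z\in B$ and large $r$,
\[
\sum_{y\in B}G_B(z,y)\operatorname{tr}\big[(a(y)-I)D^2\phi(y)\big].
\]

Tile the plane by squares of side $r^{1/2}$. Call a square good if it lies in the disc of radius $r$ about $x$, at distance at least $r^{3/4}$ from $z$ and from the boundary circle. Only $O(r^{7/4})$ vertices of $B$ lie outside good squares. By the Cauchy--Schwarz inequality, they contribute $O(Mr^{-2}\cdot r^{7/8}\cdot r)=O(Mr^{-1/8})$.

On a good square, by (S2) and (S3), the matrix $G_B(z,\cdot)D^2\phi$ has size $O(Mr^{-2}\log r)$ and oscillation $O(Mr^{-2-\chi/4}\log r)$. By (E), the sum of $a-I$ over the square is $O(r^{1-\alpha/2})$. There are $O(r)$ good squares, each with $O(r)$ vertices. Together they contribute $O\big(M(r^{-\chi/4}+r^{-\alpha/2})\log r\big)$. So any $\alpha_0<\min\{\frac18,\frac\chi4,\frac\alpha2\}$ will do. \qed

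\subsection{Proof of Lemma~\ref{LemmaImprove}}\label{SectAFlat}

The absolute constant $\theta$ is chosen at the end. If no $\ve_0$ works, then after rotations there are counterexamples $v_k$, $p_k=\frac12(z_1-s_k)_+^2$ with errors $\ve_k\to0$ and with $s_k\to0$. Put $w_k:=(v_k-p_k)/\ve_k$.

The function $|w_k|\le1$ is subharmonic. By the last of the classical facts listed in Sect.~\ref{SectBoundary}, $w_k=0$ on $\{|z|<\frac34,\ z_1\le s_k-3\sqrt{\ve_k}\}$. Comparison with harmonic measure gives
\[
|w_k|\le C(z_1-s_k+3\sqrt{\ve_k})_+\quad\text{for }|z|\le\tfrac12 .
\]
On $\{z_1>s_k+3\sqrt{\ve_k}\}$ both $v_k$ and $p_k$ are positive, so $w_k$ is harmonic there. Hence a subsequence converges uniformly on $\{|z|\le\frac12\}$ to a continuous function $w$, $|w|\le1$, which vanishes for $z_1\le0$ and is harmonic for $z_1>0$. By Schwarz reflection, there are $a,b\in\R$ and an absolute constant $C_*$ such that
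\[
|w-(a+bz_2)(z_1)_+|\le C_*|z|^3\quad\text{for }|z|\le\tfrac14 .
\]

Consider the half-plane solutions
\[
p_k':=\tfrac12\big(z_1\cos(\ve_kb)+z_2\sin(\ve_kb)-s_k+\ve_ka\big)_+^2 .
\]
The functions $(p_k'-p_k)/\ve_k$ converge uniformly to $(a+bz_2)(z_1)_+$. So $|v_k-p_k'|\le(C_*\theta^3+o(1))\ve_k$ for $|z|\le\theta$. This is a contradiction if $C_*\theta<\frac18$. \qed

\end{document}
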